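\documentclass[11pt]{amsart}
\usepackage{mathpazo,amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\cala}{{\mathcal A}}
\newcommand{\calh}{{\mathcal H}}
\newcommand{\call}{{\mathcal L}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}[defn]{Remark}
\theoremstyle{plain}
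\newtheorem{proposition}[defn]{Proposition}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{corollary}[defn]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}

\begin{document}
\title[Stable noncommutative resolutions]{Stable noncommutative resolution of singularities in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every projective variety over any field, and every projective arithmetic variety, is stably birational to a normal projective scheme which is the centre of a nonsingular order, that is, of a Cohen--Macaulay sheaf of algebras of the least possible global dimension. There is no restriction on the dimension or the characteristic. For the proof we repair the skew group ring of a wild group action by letting the group permute the irreducible representations of an auxiliary reflection group, and we show that nonsingular orders descend along purely inseparable maps once variables are adjoined. We also obtain a modular form of Auslander's McKay correspondence and a noncommutative local uniformization theorem for all valuations in positive characteristic.
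\end{abstract}
\maketitle

\section{Introduction}

Let a finite group $G\leqslant \GL(V)$ act on the polynomial ring $S=\Sym V$, and suppose that $|G|$ is invertible in the ground field. Maurice Auslander's form of the McKay correspondence \cite{Au} rests on the fact that the skew group ring $S*G$ behaves like a regular ring, however singular its centre $S^G$ may be. It is a Cohen--Macaulay (=CM) module over $S^G$, and its global dimension is $\dim S^G$. An algebra with these two properties, locally on its centre, is called a \emph{nonsingular order}. In this paper we prove that, after adjoining variables, every function field has a projective model which carries such an order.

Our starting point is the work of Ragnar-Olaf Buchweitz, Eleonore Faber and Colin Ingalls \cite{BFI}. For a reflection group the order $S*G$ is ramified along the discriminant, and they extract from it a noncommutative resolution of that hypersurface. In \cite{BFI2} they point out that the subject consists largely of examples and lacks a general theory of existence. The related problem of describing the centres of algebras of finite global dimension is \cite[Question 1.3]{DFI}.

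In characteristic zero, the centre of a nonsingular order has rational singularities \cite{SV}, so one must allow the variety to be modified, and then Hironaka's theorem \cite{Hi} gives a commutative solution. The general noncommutative existence theorems of \cite{KL} and \cite{DD} also live in characteristic zero. A substitute for Hironaka's theorem is really needed in positive and mixed characteristic. There, resolution is known up to dimension three \cite{CP}. A proof for characteristic large relative to the dimension is sketched in \cite{Rep}, and an approach to the general case is proposed in \cite{Ti}. Noncommutative resolutions have been constructed for special classes of singularities, for instance by means of the Frobenius \cite{TY}. For arbitrary varieties one has the alterations of Aise Johan de Jong \cite{dJ1,dJ2}, with refinements by Ofer Gabber and Michael Temkin, see \cite{Te2}. These replace the function field by a finite extension.

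More precisely, de Jong attaches to $X$ a regular scheme $Y\to X$ and a finite group $G$ such that $K(Y)^G$ is purely inseparable over $K(X)$. One would like to return from $Y$ to $X$ by forming $\calo_Y*G$, and two things go wrong. The action may be wild, and then $\calo_Y*G$ has infinite global dimension. Also, its centre has the wrong field of fractions.

We overcome the first obstacle with the example that motivated \cite{BFI}, the reflection group $\mu_r^N$, whose discriminant is the normal crossings divisor. Its skew group ring has automorphisms which twist by a character, cf.~\cite[\S2.2]{BFI}. They fix the centre but move every irreducible representation. Together with the permutations of the coordinates they generate the monomial group $G(r,1,N)$, and any finite group can be mapped to such a group so that no wild element fixes an irreducible representation of $\mu_r^N$. This is enough for Maschke's argument to work again.

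\begin{thma}[=Thm.~\ref{Thm:wild}]
Let a finite group $G$ act faithfully on a regular integral quasi-projective scheme $Y$, with no assumption on $|G|$. Then there is an action of $G$ on some $(\PP^1)^N$, by permuting the factors, such that $(Y\times(\PP^1)^N)/G$ carries a nonsingular order. The function field of this quotient is purely transcendental over $K(Y)^G$.
\end{thma}

For a linear action in characteristic $p$ we determine the indecomposable graded projective modules of this order. They correspond to the irreducible representations of certain subgroups of order prime to $p$. When $p\nmid|G|$ one recovers $S*G$ and Auslander's correspondence (Cor.~\ref{Cor:McKay}).

For the second obstacle we use derivations in place of automorphisms. A purely inseparable extension is a tower of steps of degree $p$. After one step a regular variety usually becomes singular, so a commutative induction stops. Nonsingular orders survive each step.

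\begin{thmb}[=Thm.~\ref{Thm:descent}]
Let $W\to X$ be a finite, surjective, purely inseparable morphism of normal quasi-projective varieties. If $W$ carries a nonsingular order, for example if $W$ is regular, then so does $X\times\Aff^m$ for some $m$.
\end{thmb}

Each step of this descent can be compactified (Prop.~\ref{Prop:step}), and we arrive at the main result.

\begin{thmc}[=Thm.~\ref{Thm:main}]
Let $k$ be a field, or an excellent Dedekind domain of characteristic zero such as $\ZZ$ or $\ZZ_p$. Let $X$ be an integral scheme, projective and flat over $k$. Then there are a normal projective $k$-scheme $X'$ and a surjective morphism $X'\to X$ such that
\begin{enumerate}[\rm(a)]
\item $K(X')$ is a purely transcendental extension of $K(X)$, and
\item $\calo_{X'}$ is the centre of a nonsingular order $\cala$.
\end{enumerate}
The Schur index of the generic fibre of $\cala$ is divisible only by primes that are not invertible in $k$.
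\end{thmc}

Theorem C is weaker than a classical resolution in three respects. The scheme $X'$ is only stably birational to $X$. We have no control over the regular locus of $X$. And $\cala$ is an order in a central simple algebra that need not be split, so it is in general not the endomorphism ring of an $\calo_{X'}$-module. What is gained over an alteration is that no algebraic extension of $K(X)$ is made, while both properness and finite global dimension are kept. As far as we know, the same statement with $\cala=\calo_{X'}$ is open.

Along a valuation the new variables can be absorbed into the ground field, so that the dimension is unchanged. Here Temkin's inseparable local uniformization \cite{Te1} takes the place of de Jong's theorem.

\begin{thmd}[=Cor.~\ref{Cor:LU}]
Let $F$ be a finitely generated extension of a field $k$ of positive characteristic. Every valuation ring of $F$ containing $k$ contains a normal affine model $R$ of $F$ such that, for some $m$, the ring $R\otimes_k k(u_1,\ldots,u_m)$ is the centre of a nonsingular order.
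\end{thmd}

Several ingredients are classical. It is known that centres of nonsingular orders in characteristic $p$ may fail to be CM \cite[Ex.~7.3]{BHM} or rational \cite[\S5]{SV}. Our results exploit this failure. The link between the global dimension of a skew group ring and free actions on idempotents is studied in \cite{Li}. Lemma~\ref{Lem:free} is a form of the argument by which every finite group is realized as the holonomy group of a flat manifold \cite{AK}. The algebras of Section~\ref{Sub:derivations} are the differential extensions of Amitsur and Jacobson \cite{Am,Ja}.

We close with the example of the quaternion group in characteristic two.

\section{The cast}\label{Sec:cast}

\begin{tabular}{ll}
$k$\dotfill & a field, or an excellent Dedekind domain of characteristic $0$\\
$K(X)$\dotfill & the function field of an integral scheme $X$\\
$G$\dotfill & a finite group, of arbitrary order\\
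$r$\dotfill & the product of the primes dividing $|G|$ that are not units in $k$\\
$I=(\ZZ/r)^N$\dotfill & the characters of $\mu_r^N$, with standard generators $\varepsilon_1,\ldots,\varepsilon_N$\\
$G(r,1,N)$\dotfill & the monomial group $I\rtimes S_N$\\
$P=(\PP^1_k)^N$\dotfill & a product of lines, with coordinates $t_1,\ldots,t_N$\\
$\calh$\dotfill & the normal crossings order on $P$\\
$\ind Q$\dotfill & the Schur index of a central simple algebra $Q$
\end{tabular}

\subsection{Conventions}
Modules are left modules. Schemes, products and group actions are over $k$. Normal schemes are understood to be integral, and a variety is an integral separated scheme of finite type over a field. If $G$ acts on a normal quasi-projective scheme $W$, then $W/G$ is normal and quasi-projective and $W\to W/G$ is finite. If $W$ is projective, so is $W/G$.

\subsection{Nonsingular orders}

\begin{defn}[{cf.~\cite[\S2]{DFI}}]
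Let $X$ be a normal noetherian scheme and $Q$ a central simple $K(X)$-algebra. An \emph{order} on $X$ is a coherent $\calo_X$-subalgebra $\cala$ of the constant sheaf $Q$, with generic fibre $Q$. We put $\ind\cala=\ind Q$. The order is \emph{nonsingular} if for every $x\in X$ the stalk $\cala_x$ is a maximal CM module over $\calo_{X,x}$ and $\gldim\cala_x=\dim\calo_{X,x}$.
\end{defn}

By normality, the centre of an order is $\calo_X$. The order $\calo_X$ is nonsingular exactly when $X$ is regular. On an affine variety, nonsingular orders are the prime homologically homogeneous rings of \cite{BH} with the given centre.

We use the following standard facts about an algebra that is module-finite over a noetherian local ring. Its global dimension is the largest projective dimension of a simple module, and it is unchanged by completion. Moreover, central localization never increases global dimension. The next lemma is well known, cf.~\cite[Thm.~3.5]{BH}. We prove it because our centres need not be CM.

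\begin{lemma}\label{Lem:closed}
An order $\cala$ on $X$ is nonsingular as soon as, for every closed point $x$, the stalk $\cala_x$ is maximal CM and $\gldim\cala_x\leqslant\dim\calo_{X,x}$.
\end{lemma}

\begin{proof}
Every point specializes to a closed point $x$. Put $Z=\calo_{X,x}$, $\Lambda=\cala_x$ and $d=\dim Z$, and let $\fp\in\Spec Z$. Since $\Lambda$ is a CM module with full support, $\Lambda_\fp$ is maximal CM and $\height\fp+\dim Z/\fp=d$, see \cite[Thm.~2.1.3]{BrH}.

If $M\neq0$ is a finitely generated $\Lambda_\fq$-module and $z\in\fq$ is a nonzerodivisor on $M$, then
\begin{equation}\label{Eq:pd}
\pd M/zM\geqslant \pd M+1 .
\end{equation}
Indeed, for $n=\pd M$ the cokernel of $z$ on $\Ext^n(M,\Lambda_\fq)$ is nonzero by Nakayama's lemma, and it embeds into $\Ext^{n+1}(M/zM,\Lambda_\fq)$. Applying \eqref{Eq:pd} to a maximal regular sequence on $\Lambda_\fp$ gives $\gldim\Lambda_\fp\geqslant\height\fp$.

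Now let $\fp\subsetneq\fq$. Take a simple $\Lambda_\fp$-module of largest projective dimension, a nonzero cyclic $\Lambda_\fq$-submodule $M$ of it, and $z\in\fq\setminus\fp$. Then \eqref{Eq:pd} shows $\gldim\Lambda_\fq>\gldim\Lambda_\fp$. Following a longest chain from $\fp$ to the maximal ideal, we get $\gldim\Lambda_\fp\leqslant d-\dim Z/\fp=\height\fp$.
\end{proof}

\subsection{Skew group rings}
If $G$ acts on a ring $B$, we write $B*G=\bigoplus_{g\in G}B\delta_g$, with $\delta_g\delta_h=\delta_{gh}$ and $\delta_gb=g(b)\delta_g$. We need Speiser's lemma: if $G$ acts faithfully on a field $E$, then every $E$-vector space with a semilinear $G$-action has a basis of invariant vectors.

\begin{lemma}\label{Lem:generic}
Let $G$ act on a central simple $E$-algebra $B$ of degree $n$, and faithfully on $E$. Then $B*G$ is central simple over $E^G$, of degree $n|G|$ and of index dividing $n$.
\end{lemma}

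\begin{proof}
By Speiser's lemma $B=B^G\otimes_{E^G}E$, so $B^G$ is central simple of degree $n$ over $E^G$. Further, $B*G=B^G\otimes_{E^G}(E*G)$ and $E*G\cong\End_{E^G}(E)$.
\end{proof}

\begin{lemma}\label{Lem:Maschke}
Let $G$ act on a commutative ring $B$, and suppose that $\sum_g g(b)=1$ for some $b\in B$. Then $\gldim B*G\leqslant\gldim B$.
\end{lemma}

\begin{proof}
For a $B*G$-module $L$, the map $l\mapsto\sum_g\delta_gb\otimes\delta_g^{-1}l$ is a $B*G$-linear section of the multiplication $(B*G)\otimes_BL\to L$. As $B*G$ is free over $B$, the source has projective dimension at most $\gldim B$.
\end{proof}

\subsection{Alterations}
These are the two deep results that we use.

\begin{theorem}[de Jong]\label{Thm:dJ}
Let $X$ be an integral projective $k$-scheme. There are a regular integral projective $k$-scheme $Y$, a finite group $G$ acting faithfully on $Y$, and a surjective $G$-invariant morphism $Y\to X$ such that $K(Y)^G$ is a finite purely inseparable extension of $K(X)$.
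\end{theorem}

See \cite[Thm.~7.3]{dJ1} for algebraically closed fields, and \cite[Thm.~5.13, Cor.~5.15]{dJ2}, also \cite[\S4.1]{CD}, for the general case.

\begin{theorem}[{Temkin \cite[Thm.~1.3.2]{Te1}}]\label{Thm:Temkin}
Let $k$ be a field, $F/k$ a finitely generated extension and $\calo\supseteq k$ a valuation ring of $F$. Let $R_0\subseteq\calo$ be a finitely generated $k$-algebra with field of fractions $F$. Then there are a finitely generated $k$-algebra $R_1$ with $R_0\subseteq R_1\subseteq\calo$ and a finite purely inseparable extension $L/F$ such that the extension of $\calo$ to $L$ is centred at a regular point of the integral closure of $R_1$ in $L$.
\end{theorem}

\section{Wild quotients and the normal crossings order}

\subsection{The skew group ring of $\mu_r^N$ and its symmetries}
Grade the Laurent polynomial ring $k[x_1^{\pm1},\ldots,x_N^{\pm1}]$ by $I=(\ZZ/r)^N$, with $\deg x_i=\varepsilon_i$. Its part of degree zero is $k[t_1^{\pm1},\ldots,t_N^{\pm1}]$, where $t_i=x_i^r$. Let $B$ be its endomorphism ring over this subring, a matrix algebra of degree $r^N$, and let $e_a\in B$ be the projection onto the part of degree $a\in I$. Then $B$ has the $k$-basis $x^me_a$, for $m\in\ZZ^N$ and $a\in I$. The $e_a$ are orthogonal idempotents with sum $1$, and
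\begin{equation}\label{Eq:rel}
x_ie_a=e_{a+\varepsilon_i}x_i .
\end{equation}

For $s\in\{\pm1\}^N$, let $H_s\subseteq B$ be the subalgebra generated by the $e_a$ and the $x_i^{s_i}$. It is free of rank $r^{2N}$ over $k[t_1^{s_1},\ldots,t_N^{s_N}]$, the coordinate ring of a standard chart of $P=(\PP^1)^N$. Inverting $t_i^{s_i}$ inverts $x_i^{s_i}$, so these algebras agree on the overlaps. They define a locally free sheaf of algebras $\calh$ on $P$, which we call the \emph{normal crossings order}. We write $H$ for $H_{(1,\ldots,1)}$. Over the complex numbers $H$ is just $k[x_1,\ldots,x_N]*\mu_r^N$, and the $e_a$ are the idempotents of the irreducible representations.

An element $g=(\beta,\sigma)$ of $G(r,1,N)=I\rtimes S_N$ acts on the set $I$ by $g\cdot a=\sigma a+\beta$. By \eqref{Eq:rel} it acts on the algebra $B$ through
\[
g(x_i)=x_{\sigma(i)},\qquad g(e_a)=e_{g\cdot a}.
\]
This permutes the $H_s$. Thus $G(r,1,N)$ acts on $\calh$, compatibly with the action of its quotient $S_N$ on $P$.

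\subsection{Moving the irreducible representations}

\begin{lemma}\label{Lem:free}
There are an $N\geqslant0$ and a homomorphism $\rho\colon G\to G(r,1,N)$ such that the stabilizer $G_a$ of every $a\in I$ has order invertible in $k$.
\end{lemma}

\begin{proof}
Identify $\ZZ/r$ with the complex $r$-th roots of unity, and $G(r,1,N)$ with the corresponding group of monomial matrices. For each subgroup $C\leqslant G$ whose order is a prime dividing $r$, choose an injective character $\chi_C\colon C\to\ZZ/r$. Let $\rho$ be the monomial representation $\bigoplus_C\operatorname{Ind}_C^G\chi_C$, with basis indexed by $\coprod_CG/C$.

If $1\neq c\in C$, then $\rho(c)$ fixes the index given by the trivial coset in $G/C$, and adds $\chi_C(c)\neq0$ to that coordinate of every $a\in I$. So no $G_a$ contains one of the groups $C$. By Cauchy's theorem $|G_a|$ is prime to $r$, hence invertible in $k$.
\end{proof}

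Fix $\rho$ as in this proof. If $|G|$ is invertible in $k$, then $r=1$ and $N=0$.

\subsection{The global dimension}

\begin{proposition}\label{Prop:gldim}
Let $s\in\{\pm1\}^N$, and let $G'\leqslant G$ be a subgroup whose permutation action fixes $s$. If $G'$ acts on a commutative $k$-algebra $S$, then
\[
\gldim\,(S\otimes_kH_s)*G'\leqslant\gldim S+N .
\]
\end{proposition}

\begin{proof}
Put $A=(S\otimes H_s)*G'$ and $A_0=(\bigoplus_aSe_a)*G'$, and let $y_i=x_i^{s_i}$. The group $G'$ permutes the $y_i$, and $A$ is a free right $A_0$-module on the monomials in the $y_i$.

Let $b=\sum_a|G'_a|^{-1}e_a$, the sum running over representatives of the $G'$-orbits on $I$. This makes sense by Lemma~\ref{Lem:free}, and $\sum_{g\in G'}g(b)=1$. Lemma~\ref{Lem:Maschke} gives $\gldim A_0\leqslant\gldim S$. Therefore
\begin{equation}\label{Eq:induced}
\pd_A(A\otimes_{A_0}L)\leqslant\gldim S\quad\text{for every $A_0$-module $L$}.
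\end{equation}

Grade $S[y]=S[y_1,\ldots,y_N]$ by $I$, with $\deg y_i=s_i\varepsilon_i$. An $A$-module is the same as an $I$-graded $S[y]$-module $M=\bigoplus_aM_a$ with a semilinear action of $G'$ such that $gM_a=M_{g\cdot a}$. Let $U$ be the free abelian group on symbols $u_i$ of degree $s_i\varepsilon_i$, permuted by $G'$ like the $y_i$. Set
\[
L_j=M\otimes_\ZZ{\textstyle\bigwedge^j}U,\qquad C_j=S[y]\otimes_SL_j\qquad(0\leqslant j\leqslant N),
\]
with the total grading and the diagonal action. For $g$ with $\rho(g)=(\beta,\sigma)$ we have $g\cdot(a+a')=g\cdot a+\sigma a'$. Hence $L_j$ is an $A_0$-module and $C_j=A\otimes_{A_0}L_j$. The Koszul differential sends $f\otimes m\otimes u_{i_1}\wedge\cdots\wedge u_{i_j}$ to
\[
\sum_{l=1}^j(-1)^{l-1}\,(fy_{i_l}\otimes m-f\otimes y_{i_l}m)\otimes u_{i_1}\wedge\cdots\wedge\widehat{u_{i_l}}\wedge\cdots\wedge u_{i_j}.
\]
It is $S[y]$-linear, homogeneous of degree zero and $G'$-equivariant, hence $A$-linear. The complex
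\[
0\longrightarrow C_N\longrightarrow\cdots\longrightarrow C_0\longrightarrow M\longrightarrow0
\]
is exact. Indeed, it is obtained by applying $-\otimes_{S[y]}M$ to the Koszul resolution of $S[y]$ over $S[y]\otimes_SS[y]$, which splits as a complex of right $S[y]$-modules. Now \eqref{Eq:induced} gives $\pd_AM\leqslant\gldim S+N$.
\end{proof}

\subsection{The order on the quotient}

\begin{theorem}\label{Thm:wild}
Let $G$ act faithfully on a regular integral quasi-projective $k$-scheme $Y$. Let it act diagonally, through $\rho$, on $W=Y\times P$ and on the pullback $\calh_W$ of $\calh$. Write $\pi\colon W\to W/G$ for the quotient map. Then:
\begin{enumerate}[\rm(a)]
\item $K(W/G)$ is purely transcendental over $K(Y)^G$, of transcendence degree $N$.
\item $\cala=(\pi_*\calh_W)*G$ is an order on $W/G$, and $\ind\cala$ divides $r^N$.
\item $\cala$ is nonsingular.
\end{enumerate}
\end{theorem}

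\begin{proof}
(a) This is the no-name lemma. By Speiser's lemma, $\bigoplus_iK(Y)t_i$ has an invariant basis $v_1,\ldots,v_N$. Then $K(W)=K(Y)(v_1,\ldots,v_N)$, and so $K(W)^G=K(Y)^G(v_1,\ldots,v_N)$.

(b) The sheaf $\cala$ is coherent and torsion free, and the generic fibre of $\calh_W$ is a matrix algebra of degree $r^N$ over $K(W)$. Apply Lemma~\ref{Lem:generic}.

(c) We check the conditions of Lemma~\ref{Lem:closed} at a closed point $z\in W/G$. Choose $w\in\pi^{-1}(z)$, let $y\in Y$ be its image, and put $S=\calo_{Y,y}$. The points of $\pi^{-1}(z)$ form one orbit, and $w$ is a closed point of its fibre over $Y$. Therefore
\[
d:=\dim\calo_{W/G,z}=\dim\calo_{W,w}=\dim S+N .
\]
The semilocal ring $(\pi_*\calo_W)_z$ is regular, all its maximal ideals have height $d$, and $\cala_z$ is a projective module over it. Thus $\depth\cala_z=d$.

Let $G_w$ be the stabilizer of the point $w$. The completion of $\cala_z$ is
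\[
\widehat\cala_z=\Big(\prod_{w'\in\pi^{-1}(z)}\widehat\calh_{W,w'}\Big)*G .
\]
Let $\epsilon$ be the identity element of the factor at $w$. Its conjugates under the $\delta_g$ are the identity elements of all the factors. So $\widehat\cala_z$ is Morita equivalent to $\epsilon\widehat\cala_z\epsilon=\widehat\calh_{W,w}*G_w$. Since $w$ is the only point above its image in $W/G_w$, this ring is the completion of $\calh_{W,w}*G_w$, a module-finite algebra over a local ring of $W/G_w$. Hence
\[
\gldim\cala_z=\gldim\calh_{W,w}*G_w .
\]

Put $s_i=-1$ if $t_i(w)=\infty$, and $s_i=1$ otherwise. Then $G_w$ fixes $s$ and acts on $S$, and $w$ is a prime of $T=S[t_1^{s_1},\ldots,t_N^{s_N}]$. An element of $T$ outside $w$ divides its $G_w$-norm, which is also outside $w$. So $\calh_{W,w}*G_w$ is a central localization of $(S\otimes H_s)*G_w$. By Proposition~\ref{Prop:gldim} its global dimension is at most $\dim S+N=d$.
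\end{proof}

\subsection{A modular McKay correspondence}\label{Sub:McKay}
In this subsection $k$ is an algebraically closed field of characteristic $p$, and $G\leqslant\GL(V)$ acts on $S=\Sym V$. Put $T=S[t_1,\ldots,t_N]$, the symmetric algebra on the sum of $V$ and a permutation representation. Grade $A=(S\otimes H)*G$ by placing $V$ and the $x_i$ in degree one.

\begin{corollary}\label{Cor:McKay}
The algebra $A$ is a nonsingular order over $T^G$. Its indecomposable graded projective modules, up to shift, correspond bijectively to the $G$-orbits of pairs $(a,\chi)$ with $a\in I$ and $\chi$ an irreducible representation of $G_a$. The index of $A$ is the order $|G|_p$ of a Sylow $p$-subgroup.
\end{corollary}

\begin{proof}
The first claim is Theorem~\ref{Thm:wild}, restricted to the open set $\Spec T^G$. The degree zero part $A_0=(\bigoplus_ake_a)*G$ is Morita equivalent to the product of the group algebras $kG_a$ over orbit representatives. Thus it is semisimple, with a simple module of dimension $[G:G_a]\dim\chi$ for each orbit of pairs. The functor $A\otimes_{A_0}-$ gives the bijection.

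Let $Q$ be the generic fibre of $A$, and $E$ the field of fractions of $T$. As $Q$ has degree $r^N|G|$, its simple module has dimension $r^N\ind Q$ over $E$. The module $A\otimes_{A_0}L$ has rank $r^N\dim_kL$ over $T$. Hence $\ind Q$ divides $[G:G_a]$. It also divides $r^N$, a power of $p$, so it divides $|G|_p$.

Conversely, let $\fm\subset T^G$ be the graded maximal ideal. The quotient of $A_\fm$ by its radical is $A_0$, so every finitely generated projective $A_\fm$-module has the form $A_\fm\otimes_{A_0}L$. Its rank is therefore divisible by $r^N|G|_p$. A lattice in the simple $Q$-module has a finite resolution by such modules, so $|G|_p$ divides $\ind Q$.
\end{proof}

\section{Noncommutative resolutions of arbitrary varieties}

Until Section~\ref{Sub:main}, $k$ is a field of characteristic $p>0$.

\subsection{Derivations of central simple algebras}\label{Sub:derivations}
For a derivation $\partial$ of a ring $\Lambda$, the Ore extension $\Lambda[\theta;\partial]=\bigoplus_{i\geqslant0}\Lambda\theta^i$ is defined by $\theta q-q\theta=\partial(q)$. By \cite[Thm.~7.5.3]{MR},
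\begin{equation}\label{Eq:Ore}
\gldim\Lambda[\theta;\partial]\leqslant\gldim\Lambda+1 .
\end{equation}
The following is essentially contained in \cite{Am} and \cite[Ch.~I]{Ja}.

\begin{lemma}\label{Lem:derivation}
Let $L=F(\alpha)$ be a purely inseparable extension of degree $p$, and $Q$ a central simple $L$-algebra. There are an $F$-linear derivation $\partial$ of $Q$ and an element $c\in Q$ such that $\xi=\theta^p-c$ is central in $Q[\theta;\partial]$ and
\[
Q'=Q[\theta;\partial]\otimes_{F[\xi]}F(\xi)
\]
is central simple over $F(\xi)$, with $\ind Q'=p\ind Q$.
\end{lemma}

\begin{proof}
A derivation extends entrywise to matrices, so we may assume that $Q$ is a division algebra. Choose an $L$-basis of $Q$, and let $\partial_0$ apply $d/d\alpha$ to the coefficients. Then $\partial_0(uv)-\partial_0(u)v-u\partial_0(v)$ is an $L$-bilinear Hochschild $2$-cocycle. It is a coboundary, because $Q$ is a separable $L$-algebra. Correcting $\partial_0$ by an $L$-linear map, we obtain a derivation $\partial$ of $Q$ extending $d/d\alpha$.

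The derivation $\partial^p$ vanishes on $L$, so $\partial^p=\ad c$ for some $c\in Q$. From $\ad\partial(c)=[\partial,\partial^p]=0$ we get $\partial(c)\in L$. Moreover $\partial^{p-1}(\partial(c))=[c,c]=0$. So $\partial(c)$ is an $F$-linear combination of $1,\alpha,\ldots,\alpha^{p-2}$, and has an antiderivative in $L$. Subtracting this from $c$, we achieve $\partial(c)=0$. Now $\xi$ commutes with $\theta$. It commutes with $Q$ as well, since $\ad\theta^p=(\ad\theta)^p$.

The ring $Q[\theta;\partial]=\bigoplus_{i<p}Q[\xi]\theta^i$ is a domain. Hence $Q'$ is a division algebra of dimension $p^2[Q:L]$ over $F(\xi)$. Suppose that $\sum_{i<p}q_i\theta^i$ is central, where $q_i\in Q\otimes_FF(\xi)$. As $[\theta^i,\alpha]=i\theta^{i-1}$, we have $q_i=0$ for $i>0$. Commuting with $Q$ forces $q_0\in L(\xi)$, and commuting with $\theta$ forces $q_0\in F(\xi)$.
\end{proof}

\subsection{Intermezzo: purely inseparable descent}

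\begin{proposition}\label{Prop:step}
Let $W\to X$ be a finite, surjective, purely inseparable morphism of degree $p$ between normal quasi-projective varieties, and let $\cala$ be a nonsingular order on $W$.
\begin{enumerate}[\rm(a)]
\item For some line bundle $\call$ on $X$, the $\PP^1$-bundle $\PP(\calo_X\oplus\call^p)$ carries a nonsingular order of index $p\ind\cala$.
\item For some $m$, the variety $X\times\Aff^m$ carries a nonsingular order.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $F=K(X)$ and $d=\dim X$. Let $Q$ be the generic fibre of $\cala$, and take $\partial,c,\xi,Q'$ from Lemma~\ref{Lem:derivation}. Since $W\to X$ is a finite homeomorphism, we may view $\cala$ as a maximal CM $\calo_X$-module, with generic fibre $Q$.

The derivation $\partial$ is $\calo_X$-linear, so $(\cala+\partial(\cala)+\calo_Xc)/\cala$ is a coherent torsion module. Its annihilator acquires a nonzero section after a sufficiently ample twist. It therefore contains an invertible ideal $\call\subseteq\calo_X$ with $\call^{-1}$ very ample.

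\emph{Construction of the order.} Let $\Spec Z\subseteq X$ be a nonempty affine open set on which $\call$ has a generator $h$, and let $\Lambda$ be the ring of sections of $\cala$ there. Then $\gldim\Lambda=d$, $h\partial(\Lambda)\subseteq\Lambda$ and $h^pc\in\Lambda$. Put
\[
\vartheta=h\theta,\qquad\eta=h^p\xi=\vartheta^p-h^pc,\qquad\tau=\eta^{-1},\qquad\Lambda_0=\Lambda[\vartheta;h\partial]\subseteq Q' .
\]
The element $\eta$ is central and monic of degree $p$ in $\vartheta$. So the filtration of $\Lambda_0$ by degree extends to a filtration of $\Lambda_0[\eta^{-1}]$, namely
\[
\Phi_j=\bigoplus_{\substack{0\leqslant i<p,\ l\in\ZZ\\ i+pl\leqslant j}}\Lambda\,\vartheta^i\eta^l,\qquad\text{with}\quad\Phi_j\Phi_{j'}\subseteq\Phi_{j+j'} .
\]
Let $\Lambda_\infty=\Phi_0$. Then
\begin{equation}\label{Eq:charts}
\Lambda_0=\bigoplus_{i=0}^{p-1}\Lambda[\eta]\,\vartheta^i,\qquad
\Lambda_\infty=\Lambda[\tau]\oplus\bigoplus_{i=1}^{p-1}\Lambda[\tau]\,\tau\vartheta^i .
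\end{equation}
These are orders in $Q'$ over $Z[\eta]$ and $Z[\tau]$, and $\Lambda_\infty[\tau^{-1}]=\Lambda_0[\eta^{-1}]$. They do not change when $h$ is multiplied by a unit of $Z$, and they are compatible with localization of $Z$. The schemes $\Spec Z[\eta]$ and $\Spec Z[\tau]$ are the standard charts of $\PP(\calo_X\oplus\call^p)$. We have thus defined an order $\cala'$ in $Q'$ on this bundle.

\emph{Nonsingularity.} By \eqref{Eq:charts}, $\cala'$ is maximal CM. All closed points have local dimension $d+1$, and $\gldim\Lambda_0\leqslant d+1$ by \eqref{Eq:Ore}. In view of Lemma~\ref{Lem:closed}, it remains to show that $\pd M\leqslant d+1$ for every simple $\Lambda_\infty$-module $M$ with $\tau M=0$.

Consider the ideal $J=\Phi_{-1}$ of $\Lambda_\infty$. We have $\Lambda_\infty/J\cong\Lambda$ and $J^p\subseteq\Phi_{-p}=\tau\Lambda_\infty$. Hence $JM=0$. For $u\in J$,
\[
u=(u\vartheta)\cdot\vartheta^{p-1}\tau-(uh^pc)\cdot\tau ,
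\]
where $u\vartheta,\,uh^pc\in\Lambda_\infty$ and $\vartheta^{p-1}\tau,\,\tau\in J$. By the dual basis lemma, $J$ is a projective left $\Lambda_\infty$-module. Change of rings now gives
\[
\pd_{\Lambda_\infty}M\leqslant\pd_\Lambda M+\pd_{\Lambda_\infty}\Lambda\leqslant d+1 .
\]
This proves (a).

For (b), choose sections $f_1,\ldots,f_m\in F$ that generate the fractional ideal $\call^{-p}$, and let $u_1,\ldots,u_m$ be coordinates on $\Aff^m$. The substitution $\xi\mapsto\sum_if_iu_i$ defines a morphism from $X\times\Aff^m$ to the union of the charts $\Spec Z[\eta]$. On such a chart it reads $\eta\mapsto\sum_i(h^pf_i)u_i$. Locally on $X$ one of the coefficients is a unit, and then $Z[u_1,\ldots,u_m]$ is a polynomial ring in $m-1$ variables over $Z[\eta]$. So the pullback of $\cala'$ is locally a polynomial ring in $m-1$ variables over $\Lambda_0$. It is a maximal CM order of global dimension at most $d+m$, hence nonsingular.
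\end{proof}

\begin{theorem}\label{Thm:descent}
Let $W\to X$ be a finite, surjective, purely inseparable morphism of normal quasi-projective varieties. If $W$ carries a nonsingular order, then for some $m$ so do $X\times\Aff^m$ and $X\otimes_kk(u_1,\ldots,u_m)$.
\end{theorem}

\begin{proof}
We use induction on the degree, the case of degree one being trivial. Let $W'$ be the normalization of $X$ in an intermediate field over which $K(W)$ has degree $p$. By Proposition~\ref{Prop:step}(b), some $W'\times\Aff^{m'}$ carries a nonsingular order. Apply the induction hypothesis to $W'\times\Aff^{m'}\to X\times\Aff^{m'}$. The last claim follows by localization.
\end{proof}

We also need to know that a purely inseparable subfield has a model.

\begin{lemma}\label{Lem:model}
Let $W$ be a normal projective variety, and let $k\subseteq F\subseteq K(W)$ be a field with $K(W)/F$ finite and purely inseparable. Then the space $W$ with the sheaf $\calo_W\cap F$ is a normal projective variety $W'$ with function field $F$, and $W\to W'$ is finite. A dominant morphism $W\to X$ of varieties with $K(X)\subseteq F$ factors through $W'$.
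\end{lemma}

\begin{proof}
Choose a power $q$ of $p$ with $K(W)^q\subseteq F$. The relative $q$-th Frobenius of $W$ is a finite homeomorphism onto a projective scheme, and its image has structure sheaf $k[\calo_W^q]$. The sheaf $\calo_W\cap F$ is a quasi-coherent $k[\calo_W^q]$-subalgebra of $\calo_W$. So $W'$ is a projective variety and $W\to W'$ is finite. Normality is inherited from $W$. If $f/g\in F$ with $f,g\in\calo_W$, then $fg^{q-1}$ and $g^q$ lie in $\calo_W\cap F$, whence $K(W')=F$. Finally, local functions on $X$ pull back into $\calo_W\cap F$.
\end{proof}

\subsection{The main theorem}\label{Sub:main}

\begin{theorem}\label{Thm:main}
Let $k$ be a field or an excellent Dedekind domain of characteristic zero, and let $X$ be an integral scheme, projective and flat over $k$. There are a normal projective $k$-scheme $X'$, a surjective morphism $X'\to X$ with $K(X')/K(X)$ purely transcendental, and a nonsingular order $\cala$ on $X'$. No prime that is invertible in $k$ divides $\ind\cala$.
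\end{theorem}

\begin{proof}
Take $Y\to X$ and $G$ from Theorem~\ref{Thm:dJ}. By Theorem~\ref{Thm:wild}, the normal projective $X$-scheme $W_0=(Y\times P)/G$ carries a nonsingular order of index dividing $r^N$, and $K(W_0)=K(Y)^G(v_1,\ldots,v_N)$. If $K(X)$ has characteristic zero, then $K(Y)^G=K(X)$, and we take $X'=W_0$.

Otherwise $k$ is a field of characteristic $p$. Choose fields
\[
K(Y)^G=F_0\supset F_1\supset\cdots\supset F_e=K(X),
\]
each purely inseparable of degree $p$ over the next. Suppose that, for some $j<e$, we have a normal projective variety $W_j$ over $X$ with $K(W_j)=F_j(\mathbf v)$ for a finite set $\mathbf v$ of indeterminates, and a nonsingular order on $W_j$ whose index is a power of $p$. This holds for $j=0$.

Lemma~\ref{Lem:model}, applied to $F_{j+1}(\mathbf v)$, factors $W_j\to X$ through a finite purely inseparable morphism $W_j\to W_j'$ of degree $p$. By Proposition~\ref{Prop:step}(a), a $\PP^1$-bundle $W_{j+1}$ over $W'_j$ carries a nonsingular order whose index is again a power of $p$. It is a normal projective variety over $X$, with function field $F_{j+1}(\mathbf v,\xi)$. Take $X'=W_e$. In both cases $X'\to X$ is proper and dominant, hence surjective.
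\end{proof}

\subsubsection*{Coda: keeping the dimension}
In the next three statements $k$ is a field of characteristic $p$, and the new variables are put into the field of constants.

\begin{corollary}[Noncommutative local uniformization]\label{Cor:LU}
Let $R_0\subseteq\calo\subseteq F$ be as in Theorem~\ref{Thm:Temkin}. There are a normal finitely generated $k$-algebra $R$ with $R_0\subseteq R\subseteq\calo$ and an $m$ such that $R\otimes_kk(u_1,\ldots,u_m)$ is the centre of a nonsingular order.
\end{corollary}

\begin{proof}
Let $Z$ be the integral closure of $R_1$ in $L$, with $R_1$ and $L$ as in Theorem~\ref{Thm:Temkin}. Choose $f\in Z$ outside the centre of the valuation such that $Z_f$ is regular. Replacing $f$ by a $p$-power of it, we may assume $f\in F$. Then $f$ is a unit of $\calo$. The ring $Z\cap F$ is the normalization of $R_1$, and we put $R=(Z\cap F)_f\subseteq\calo$. Apply Theorem~\ref{Thm:descent} to $\Spec Z_f\to\Spec R$.
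\end{proof}

\begin{corollary}
Suppose that a projective variety $X$ has a purely inseparable alteration by a regular projective variety. Then there are a birational morphism $X'\to X$ from a normal projective variety and an $m$ such that $X'\otimes_kk(u_1,\ldots,u_m)$ carries a nonsingular order.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{Lem:model} to the alteration, with $F=K(X)$, and then Theorem~\ref{Thm:descent}.
\end{proof}

That regular purely inseparable alterations always exist is a conjecture of Dan Abramovich and Frans Oort \cite[2.9]{AO}. Theorem~\ref{Thm:main} does not depend on it.

\begin{corollary}
Let $k$ be perfect, $q$ a power of $p$, and $f\in R=k[x_1,\ldots,x_n]$ not a $p$-th power. Let $T$ be the normalization of $R[z]/(z^q-f)$. Then some $T\otimes_kk(u_1,\ldots,u_m)$ is the centre of a nonsingular order.
\end{corollary}

\begin{proof}
The polynomial ring $R^{1/q}$ is finite and purely inseparable over $T$.
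\end{proof}

\begin{remark}
The resolution of a discriminant $\Delta$ in \cite{BFI} passes through a nonsingular order over the double cover $z^2=\Delta$. In characteristic zero such an order can exist only if the double cover has rational singularities \cite{SV}. By the last corollary, in characteristic two the normalized double cover branched along any reduced hypersurface carries one, after extending the constants.
\end{remark}

\section{Extended example: $Q_8$ in characteristic two}

We keep the notation of Section~\ref{Sub:McKay}. As a warm-up, let $G=\langle\sigma\rangle$ have order $p$. Then $N=1$, and for a suitable choice of character $\sigma$ fixes $x=x_1$ and sends $e_a$ to $e_{a+1}$. The $e_a$ are all conjugate in $A$, so $A$ is Morita equivalent to $e_0Ae_0$. This ring is generated over $S$ by $w=x\delta_\sigma^{-1}e_0$, with $ws=\sigma^{-1}(s)w$ and $w^p=t_1$. We recover the skew polynomial ring $S[w;\sigma^{-1}]$, with centre $S^G[t_1]$.

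Now let $p=2$, and let $G=Q_8$ act faithfully on a vector space $V$ of dimension $n$. The ordinary skew group ring $S*G$ has one graded simple module up to shift, and its global dimension is infinite. The only subgroup of order two is the centre $C=\{\pm1\}$. So $N=4$, and $G/C$ permutes $t_1,\ldots,t_4$ as in its regular representation. The element $-1$ acts on $I=(\ZZ/2)^4$ as the translation by $(1,1,1,1)$, and the action of $G$ on $I$ is free.

An element of order four acts as $(\beta,\sigma)$, where $\sigma$ is a product of two disjoint transpositions and $\beta+\sigma\beta=(1,1,1,1)$. The coordinates of $\beta$ therefore have even sum. It follows that the sixteen characters of $\mu_2^4$ fall into two orbits, those with even and those with odd coordinate sum, and that $A_0\cong M_8(k)\times M_8(k)$.

To find the quiver of $A$, take $0$ and $\varepsilon_1$ as orbit representatives. In degree one, $e_0Ae_0$ is $Ve_0$. The degree one part of $e_{\varepsilon_1}Ae_0$ has as a basis the four elements $x_i\delta_{g_i}e_0$, where $g_i$ is determined by $g_i\cdot0=\varepsilon_1-\varepsilon_i$. The same holds with the two vertices exchanged. Together with Corollary~\ref{Cor:McKay} this gives:

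\begin{proposition}
For $G=Q_8$ in characteristic two, the invariant ring $S[t_1,\ldots,t_4]^G$ is the centre of a nonsingular order $A$ of global dimension $n+4$ in $M_{16}(D)$, where $D$ is a division algebra of degree $8$. The quiver of $A$ has two vertices, $n$ loops at each vertex, and four arrows in each direction between them.\qed
\end{proposition}

\end{document}
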